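\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}\def\F{\mathbb{F}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}\def\C{\mathbb{C}}\def\D{\mathbb{D}}
\def\B{\mathcal{B}}\def\M{\mathcal{M}}\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cV{\mathcal{V}}\def\fu{\mathfrak{u}}
\def\Fl{\mathcal{F}\ell}\def\BC{\mathcal{BC}}
\def\St{\mathrm{St}}\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}
\def\Aut{\mathrm{Aut}}\def\Mod{\mathrm{Mod}}\def\Red{\mathrm{Red}}
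\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\Spa{\mathrm{Spa}}
\def\Spd{\mathrm{Spd}}\def\Bun{\mathrm{Bun}}\def\Sh{\mathrm{Sh}}
\def\ind{\mathrm{ind}}\def\EP{\mathrm{EP}}
\def\lan{\langle}\def\ran{\rangle}\def\ra{\rightarrow}\def\dra{\dashrightarrow}
\def\ov{\overline}\def\wh{\widehat}\def\wt{\widetilde}

\begin{document}

\title{A Borel-Serre theorem for local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Borel and Serre proved that the compactly supported cohomology of a Bruhat-Tits building is the Steinberg representation, in the top degree. We prove the analogue for every basic local Shimura datum $(G,\{\mu^{-1}\},b)$. The compactly supported rational cohomology of the Berkovich space of a component of the infinite level local Shimura variety is the tensor product of the Steinberg representations of $G$ and $G_b$, in degree equal to the dimension. This determines the weight zero part of the $\ell$-adic cohomology in each degree and at each level. The proof is local and puts no condition on $G$ or $p$. We deduce the compactly supported topological cohomology of $p$-adic period domains. We also show, for a large class of Shimura varieties of Hodge type and arbitrary level at $p$, that the components of their Berkovich spaces have the rational cohomology of a wedge of spheres.
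\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$. This paper is about the topology of local Shimura varieties and of the $p$-adic period domains which they cover. Like Bruhat-Tits buildings, these spaces play the role of symmetric spaces for $p$-adic groups. For a building, the basic topological result is the theorem of Borel and Serre \cite{BS}: its compactly supported cohomology vanishes outside the top degree, where it is the Steinberg representation. We show that the same is true for the Berkovich spaces of all basic local Shimura varieties.

Let $F|\Q_p$ be a finite extension and $C$ the completion of $\ov F$. Let $(G,\{\mu^{-1}\},b)$ be a basic local Shimura datum over $F$. Put $J=G_b$ and $d=\dim\Fl(G,\mu)$. The local Shimura variety at infinite level \cite{SW} is a diamond $\M$ over $C$ with an action of $G(F)\times J(F)$. It is a $G(F)$-torsor over the admissible locus, and a $J(F)$-torsor over the Hodge-Tate period domain $\Fl(G,\mu)^b$, which is the open Newton stratum of the flag variety \cite{CS,CFS}.

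Shen and Zhao \cite{SZ} proved that the map of R\'emy-Thuillier-Werner \cite{RTW} sends the building $\B(G,F)$ onto a closed subset of $\Fl(G,\mu)^b$. For $\GL_n$ in the coprime case they also constructed a retraction. They end their paper by recalling the Borel-Serre theorem and asking which representations arise from the building inside the period domain, and what this geometry gives when combined with the work of Fargues-Scholze \cite{FS}. Their question concerns the \'etale cohomology of the preimage of the building, which we do not compute. We study the whole local Shimura variety, and find that the Borel-Serre theorem holds for it in an exact form.

Here is what was known. The $\ell$-adic cohomology of the weakly admissible locus is computed in \cite{SS91,DOR}, but that locus is in general larger than the period domain. For the Lubin-Tate and Drinfeld towers, every cohomology group was determined by Boyer \cite{Boy} and Dat \cite{Dat} using global methods, and Theorem \ref{A} for these towers follows from their work. For general data, Hansen-Kaletha-Weinstein \cite{HKW} treat the alternating sum of the cohomology groups, up to non-elliptic representations and without the Weil group action. Hansen \cite{Han} treats individual degrees at supercuspidal parameters, under a uniformization hypothesis. The conjecture of \cite{Han} that local Shimura varieties are Stein would give the vanishing below degree $d$ in Theorem \ref{A}. Yang \cite{Yang} has recently proved that conjecture for $\GL_n$ over $\Q_p$, with $n$ odd and $\mu=(1,1,0^{n-2})$. The categorical local Langlands conjecture is expected to describe all of the cohomology. See \cite{HM,GHILZ} for recent progress on it, which we do not use.

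We now state the results. Write $[Y]$ for the Berkovich topological space of a diamond $Y$, and $H^i_c[Y]=H^i_c([Y],\Q)$. Let $G^+$ be the group of $F$-points of the product of those $F$-simple factors of $G_{sc}$ on which $\mu$ is non trivial. Define $J^+$ in the same way. Let $\St_G,\St_J$ be their Steinberg representations and $r_G,r_J$ their $F$-ranks. There is a diamond $\M^\circ$ with an action of $G^+\times J^+$ such that
\[\M=G(F)\times^{G^+}\M^\circ=J(F)\times^{J^+}\M^\circ .\]
When $G_{der}$ is simply connected and $G^+=G_{der}(F)$, it is a connected component of $\M$ by \cite{GLX}.

\begin{thm}[Theorem \ref{main}]\label{A}
For every basic local Shimura datum, we have as representations of $G^+\times J^+$
\[H^i_c[\M^\circ]\cong\begin{cases}\St_G\boxtimes\St_J,& i=d,\\ 0,& i\neq d.\end{cases}\]
\end{thm}

By results of Berkovich \cite{Ber00} and Vezzani \cite{Vez}, topological cohomology is the weight zero part of $\ell$-adic cohomology (Proposition \ref{weight}). So the theorem computes this part for all basic local Shimura varieties, including those attached to exceptional, wildly ramified or non quasi-split groups. One consequence is that a discrete series with the Fargues-Scholze parameter of the trivial representation is a twist of the Steinberg representation, for simple adjoint groups not of type $G_2,F_4,E_8$ (Corollary \ref{packet}).

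Dividing by $J^+$, we can compare the period domain with the building.

\begin{thm}[Theorem \ref{period}]\label{B}
The group $H^i_c[\Fl(G,\mu)^b_C]$ is $\St_G$ for $i=d-r_J$, and is zero otherwise. If $\mu$ is non-degenerate and $d\neq r_G+r_J$, there is no proper retraction of the period domain onto $\B(G,F)$.
\end{thm}

Thus the period domain and the building carry the same representation, but in general in different degrees. For $\GL_5$ and $\mu=(1,1,0,0,0)$ the degree is $6$ for the period domain and $4$ for the building.

The last result is global. Let $(\mathsf G,\mathsf X)$ be a Shimura datum of Hodge type and of dimension $d\geq1$. Assume that $\mathsf G_{der}$ is simply connected and almost $\Q$-simple, that $p>2$, and that $G=\mathsf G_{\Q_p}$ is unramified. Let $\mathsf I$ be the definite inner form of $\mathsf G$ attached to the basic locus, so that $\mathsf I_{\Q_p}=J$. Let $\cA_0$ be the space of locally constant functions on $\mathsf I(\Q)\backslash\mathsf I(\A_f)$ which are orthogonal to all characters.

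\begin{thm}[Theorem \ref{global}]\label{Cthm}
For every level $K$ we have $H^i([\Sh_{K,C}],\Q)=0$ for $i\neq0,d$. Moreover, as representations of $G^+\times\mathsf G(\A_f^p)$,
\[\varinjlim_K H^d([\Sh_{K,C}],\C)\cong\St_G\otimes\Hom_{J^+}(\St_J,\cA_0).\]
\end{thm}

For modular curves this is the familiar description of the dual graph of the reduction by Igusa curves and supersingular points. In general it is an analogue of Garland's vanishing theorem for quotients of buildings. No semistable model is needed. Harris \cite{Har} used Berkovich spaces earlier to study a different weight zero contribution, the one coming from the cusps.

The proof of Theorem \ref{A} has three steps. The first starts from an idea of Raynaud \cite{Ray}: \'etale covers of a disc whose group is a $p$-group are trees. Let $P=MU$ be a parabolic subgroup of $G$. Over the open Bruhat cell, $\M$ is a $U(F)$-torsor over a space of $P$-reductions. We let the modification degenerate to zero. This adds a centre to a family of punctured discs, and the torsor extends over the centre. It follows that $H^i_c[\M]|_P$ has the form $C_c^\infty(U(F))\otimes\sigma$, and a Frobenius argument controls $\sigma$. We prove that only multiples of the Steinberg representation behave in this way. In the second step we show that the cohomology is non zero, and compute its Euler-Poincar\'e norm, using the spectral action of \cite{FS}. In the third step we find the degree. We compose modifications until we return to the same component of $\Bun_{G_{ad}}$, and compare the resulting shift of degree with the one given by Levi subgroups.

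The paper is organized as follows. Section \ref{s2} contains the topological lemmas. Section \ref{s3} introduces the spaces of modifications and reductions. Sections \ref{s4}, \ref{s5} and \ref{s6} carry out the three steps. Section \ref{s7} gives the applications and some open problems.

\medskip
\noindent\textbf{Notations}:
\begin{itemize}
\item $\pi$ is a uniformizer of $F$, $\F_q$ is the residue field, and $k=\ov\F_q$.
\item $X_S$ is the Fargues-Fontaine curve over a perfectoid space $S$ over $k$. If $S$ lies over $C$, it has a divisor $\infty$. We write $\BC(\cV)$ for the Banach-Colmez space of sections of $\cV$.
\item $\nu_\cE$ is the central rational cocharacter giving the Harder-Narasimhan slope of a semistable bundle $\cE$.
\item Representations are smooth, in characteristic zero, and $\ind$ is compact induction.
\item For a simply connected group $H$ of rank $r$, the Steinberg representation $\St$ of $H(F)$ is absolutely irreducible and self-dual. It is trivial if $r=0$. Its Jacquet modules are twists of Steinberg representations. We have (cf. \cite{BW} Chapter X and \cite{SS97})
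\begin{equation}\label{St}
\St\otimes^L_{H(F)}\St=\Q,\qquad \St\otimes^L_{H(F)}\Q=\Q[r].
\end{equation}
In particular $\St$ has no higher self-extensions.
\end{itemize}

\section{Berkovich spaces of diamonds}\label{s2}

In this section we collect the formal properties of $H^*_c[Y]$, and then prove two vanishing lemmas.

\subsection{Fibers, quotients and products}
A locally spatial diamond $Y$ is \emph{taut} if it is quasi-separated and quasi-compact opens have quasi-compact closure. Its maximal Hausdorff quotient $[Y]$ is then locally compact, cf. \cite{Hub} Lemma 8.1.8 and \cite{Sch} section 13. Tautness passes to the source of a qcqs or partially proper map of locally spatial diamonds (\cite{Sch} section 18). A locally closed subset of $[Y]$ defines a taut subdiamond. The functor $[-]$ takes qcqs maps to proper maps, and commutes with cofiltered limits along such maps.

If a locally profinite group $H$ acts on $Y$, then $H^i_c[Y]$ is a smooth representation, and $H^i_c[Y]^K=H^i_c([Y]/K,\Q)$ for compact $K$. We view $R\Gamma_c[Y]$ as a complex of smooth representations, using compactly supported Alexander-Spanier cochains on the spaces $[Y]/K$.

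Let $f:Y\ra Z$ be a map of taut diamonds. A \emph{geometric fiber} is a pullback to $\Spa\,K=\Spa(K,\cO_K)$, with $K$ algebraically closed. The subdiamond defined by a point $z\in[Z]$ is the quotient of such a point $\ov z$ by a profinite group $\Gamma_z$ (\cite{Sch} Proposition 21.9). By topological base change,
\begin{equation}\label{stalk}
(R^i[f]_!\Q)_z=H^i_c[Y_{\ov z}]^{\Gamma_z}.
\end{equation}

Suppose that $f$ is a torsor under the group $H$ of $F$-points of a reductive or unipotent group. The stalks of $[f]_!\Q$ are compactly induced from compact subgroups, so they are flat. Integration over $H$ identifies the coinvariants of this sheaf with $\Q$. For a representation $\rho$ of $H$, put $\cL_\rho=[f]_!\Q\otimes_H\rho$. We get
\begin{equation}\label{quot}
R\Gamma_c([Z],\cL_\rho)=R\Gamma_c[Y]\otimes^L_H\rho,\qquad R\Gamma_c[Z]=R\Gamma_c[Y]\otimes^L_H\Q.
\end{equation}

\begin{lem}\label{kunneth}
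\begin{enumerate}
\item For taut $Y,Z$ over $C$, we have $R\Gamma_c[Y\times_CZ]=R\Gamma_c[Y]\otimes R\Gamma_c[Z]$.
\item For taut $Y$ over $k$ and a discrete algebraically closed field $k'|k$, we have $R\Gamma_c[Y\times_k\Spd\,k']=R\Gamma_c[Y]$.
\end{enumerate}
\end{lem}
\begin{proof}
The maps to $[Y]\times[Z]$ and to $[Y]$ are proper. Each fiber is the quotient by a profinite group of the Berkovich spectrum of $K\wh\otimes_{K_0}K'$, where $K_0,K,K'$ are complete and algebraically closed. In (2) the fields $K_0$ and $K$ are trivially valued. It suffices to show that this spectrum is acyclic.

By transfinite induction, proper base change and continuity of cohomology, we may assume that $K$ is a completed algebraic closure of $K_0(T)$. The spectrum is then a cofiltered limit of fibers of maps $W^{an}_{K'}\ra W^{an}$, for smooth curves $W$ over $K_0$. By the semistable reduction theorem, such a fiber is a point with a possibly empty family of open discs attached to it. So it is contractible.
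\end{proof}

\subsection{Covers of discs}
Call a locally profinite group \emph{ind-pro-$p$} if it is an increasing union of open pro-$p$ subgroups. The main example is $U(F)$, with $U$ unipotent.

\begin{definition}
A taut diamond $Y$ is \emph{negligible} if $H^*_c[Y']=0$ for every torsor $Y'\ra Y$ under an ind-pro-$p$ group, the trivial group included.
\end{definition}

By \eqref{stalk}, $Y$ is negligible if it maps to a taut diamond with negligible geometric fibers. Over a spatial diamond, a torsor under an ind-pro-$p$ group reduces to an open pro-$p$ subgroup, by quasi-compactness. It is therefore a disjoint union of limits of torsors under finite $p$-groups. The first part of the next lemma is in substance due to Raynaud \cite{Ray}.

\begin{lem}\label{disc}
Over an algebraically closed perfectoid field $K$, the following are negligible:
\begin{enumerate}
\item open discs, and affine spaces of positive dimension;
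\item the automorphism group $\underline{\Aut}(\cE)$ of a non semistable $G$-bundle $\cE$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $D$ be a closed disc with algebra $A=K\lan T\ran$ and Gauss point $\eta$. Let $Y\ra D$ be a connected finite \'etale Galois cover whose group is a $p$-group.

We claim that $Y$ has only one point above $\eta$. Otherwise the decomposition group lies in a normal subgroup of index $p$. We then get a connected cover of degree $p$, with algebra $B$, which splits over $\eta$. The ring $B^\circ$ is finite over $A^\circ$. Its reduction $\wt B$ is torsion free over $\wt K[T]$, hence free, and it is generically split. Lift a basis of $\wt B$ to a basis of $B^\circ$. The discriminant is a unit of $A$ of norm one, hence a unit of $A^\circ$. So $\wt B$ is \'etale and generically split, hence split. Then $B$ is split, a contradiction.

Next we claim that $[Y]$ is contractible. It retracts onto a finite graph, so we must exclude a loop. Given a loop, choose a point $y$ on it whose image $x$ is minimal, for the order on the tree $[D]$, in the image of the loop. Since the fibers are finite, $x\neq\eta$, and both arcs of the loop at $y$ leave $x$ in the direction of $\eta$. Let $D'$ be a closed disc with radius in $|K^\times|$ whose Gauss point $\eta'$ lies slightly above $x$. Follow the two arcs until they first lie over $\eta'$. We find two points over $\eta'$ in one component of the preimage of $D'$. This contradicts the first claim.

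Consequently the preimage of $[D]\setminus\{\eta\}$ has no compactly supported cohomology. An open disc or an affine line is an increasing union of open subsets of the form $[D]\setminus\{\eta\}$, so it is negligible. For $\A^m$, project to $\A^{m-1}$.

(2) By \cite{FS} Proposition III.5.1, $\underline{\Aut}(\cE)$ is a successive extension of a locally profinite group by positive Banach-Colmez spaces, not all zero. So it suffices to treat $\BC(\cO(a/h))$ with $a,h>0$ coprime. There is an injection $\cO(1/h)\ra\cO(a/h)$, with torsion cokernel $\mathcal Q$. The geometric fibers of $\BC(\cO(a/h))\ra\BC(\mathcal Q)$ are copies of $\BC(\cO(1/h))$. This is the perfection of an open disc, by \cite{FS} Proposition II.2.5.
\end{proof}

We need a version in which the disc is replaced by the formal spectrum of a large valuation ring.

\begin{lem}\label{bigdisc}
Let $K$ be an algebraically closed perfectoid field over $k$, and give $\cO_K$ its valuation topology. For every taut diamond $Y$ over $k$, the diamond $\Spd\,\cO_K\times_kY$ is negligible.
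\end{lem}
\begin{proof}
Choose a pseudo-uniformizer $\varpi$, and normalize the valuation by $v(\varpi)=1$. The product is qcqs over the open disc $\Spd\,k[[\varpi]]\times_kY$, so it is taut. Lift the residue field to a subfield $k'\subset\cO_K$ containing $k$. Projecting to $\Spd\,k'\times_kY$, we reduce to
\[\D=\Spd\,\cO_K\times_{k'}\Spa\,K',\]
with $K'$ algebraically closed. At a point of $[\D]$ we have $|f|=|\varpi|^{v(f)}$ for all non zero $f\in\cO_K$. For $0<r<1$, let $\D_{\leq r}$ and $\D_r$ be the loci $|\varpi|\leq r$ and $|\varpi|=r$. The sets $\D_{\leq r}\setminus\D_r$ are open and exhaust $\D$. So it suffices to prove the following: a torsor over $\D_{\leq r}$ under a finite $p$-group has the same cohomology as its restriction to $\D_r$.

A \emph{chart} is a local subring $A$ dominated by $\cO_K$, which is the local ring of a smooth $k'$-variety at a closed point, together with parameters $x_1,\dots,x_n$. A second chart \emph{refines} it if it contains $A$ and each $x_i$ is a unit times a monomial in the new parameters. Any finitely many non zero elements of $\cO_K$ are units times monomials in some chart. Indeed, apply de Jong's theorem \cite{dJ} to the algebra they generate and to their product. The function field of the alteration embeds in $K$. The valuation has a centre by properness, and this centre has residue field $k'$. Thus the charts form a filtered system with union $\cO_K$.

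For a chart, the tube over $K'$ of the closed point is the open unit polydisc with coordinates $x_i$. Inside it put
\[B_A=\{|x_i|\leq r^{v(x_i)}\text{ for all }i\},\qquad T_A=\{|x_i|=r^{v(x_i)}\text{ for all }i\}.\]
Refinements respect these sets, and $\D_{\leq r}=\varprojlim B_A$, $\D_r=\varprojlim T_A$. The torsor descends to some $B_A$, by \cite{Sch} Proposition 11.23. Stratify $B_A\setminus T_A$ by the first index $i$ with $|x_i|<r^{v(x_i)}$. Each stratum is fibered in open discs, so it is negligible. Hence the covers of $B_A$ and $T_A$ have the same cohomology. Now pass to the limit.
\end{proof}

\section{Modifications and parabolic reductions}\label{s3}

In this section we describe the two kinds of spaces which enter the proof. We use freely the theory of $G$-bundles on the Fargues-Fontaine curve, as in \cite{FS} Chapters II and III.

\subsection{Local Shimura varieties}\label{comp}
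Let $\mu$ be minuscule. For $G$-bundles $\cE,\cE'$ over $C$, let $\Mod_\mu(\cE,\cE')$ be the diamond of modifications $\cE\dra\cE'$ at $\infty$ of type $\mu$. For $\GL_n$ and $\mu=(1^a,0^{n-a})$, these are the injections whose cokernel is locally free of rank $a$ on $\infty$.

Suppose that $\cE$ and $\cE'$ are semistable, and that their degrees in $\pi_1(G)_\Gamma$ differ by $\mu$. Here $\Gamma=\mathrm{Gal}(\ov F|F)$. Then $\Mod_\mu(\cE,\cE')$ is a basic local Shimura variety at infinite level, for the groups $\Aut(\cE)$ and $\Aut(\cE')$. The space $\M$ is the case where $\cE$ is trivial and $\cE'=\cE_b$. Inverting modifications exchanges the two groups, so \emph{every statement below is symmetric in $G$ and $J$}.

Let $H$ be the simply connected group with $H(F)=G^+$, and fix $x_0\in\M(C)$. Define
\[\M^\circ(S)=\{h\in H(X_S\setminus\infty)\text{ meromorphic}\mid x_0h\text{ has type }\mu\}.\]
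The modifications of $\cE_b$ parametrized by the de Rham flag variety form one orbit of the twist of $H$ at $\infty$. Through $x_0$ they are therefore induced by modifications of the trivial $H$-bundle. Such an $H$-bundle is trivial if and only if it is semistable, and this holds if and only if the induced $G$-bundle is semistable. So $\M^\circ$ is a $G^+$-torsor over the admissible locus, and $\M=G(F)\times^{G^+}\M^\circ$. Conjugation by $x_0$ gives the same description in terms of $J^+$.

The space $\M^\circ$ depends only on the adjoint datum, and it is a product over the simple factors of $G_{ad}$. By Lemma \ref{kunneth} it is enough to prove Theorem \ref{A} when $G_{ad}$ is $F$-simple and $\mu$ is not central. We are free to replace $G$ by any group with the same adjoint datum. The finite levels are analytic spaces of dimension $d$, so $H^i_c[\M^\circ]=0$ for $i>d$ by \cite{Ber90} Theorem 3.2.6.

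\subsection{Spaces of reductions}\label{bruhat}
Let $P=MU$ be an $F$-parabolic subgroup, with $\fu=\mathrm{Lie}\,U$. For a $G$-bundle $\cE$, let $\Red_P(\cE)$ be the sheaf of its $P$-reductions. For an $M$-bundle $\cF$, let $R(\cE,\cF)$ be the sheaf of $P$-reductions $\cP$ of $\cE$ with an isomorphism $\cF\cong\cP/U$. Over a perfectoid base both are partially proper locally spatial diamonds, cf. \cite{FS} Theorem IV.4.2. We call $\cF$ \emph{negative} if it is semistable and all slopes of $\fu_\cF=\cF\times^M\fu$ are negative.

Choose a maximal torus in $M_{\ov F}$ and a Borel subgroup in $P_{\ov F}$ containing it. \emph{We take $\mu$ antidominant.} A modification $\cE\dra\cE'$ of type $\mu$ identifies the $P$-reductions $\cP$ of $\cE$ with the $P$-reductions $\cP'$ of $\cE'$. It induces a modification $\cF\dra\cF'$ of the associated $M$-bundles. The type $\mu'\in W_M\backslash W\mu$ of the latter is the Bruhat position of the modification relative to the reduction. This holds in families over each Bruhat stratum, cf. \cite{CFS} section 2. The Bruhat decomposition gives two facts.
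\begin{enumerate}
\item[(B1)] Fix $\cP'$ and a modification $\cF\dra\cF'$ of type $\mu'$. The modifications of $\cE'$ inducing it form an affine space. Its dimension is the number of roots $\alpha$ of $U$ with $\lan\alpha,\mu'\ran>0$. This is positive unless $\mu'$ is the class of $\mu$.
\item[(B2)] If $\mu'=\mu$, the modification extends to a homomorphism $\phi:U_{\cF'}\ra U_\cF$ over the whole curve. Viewed as a $U_\cF$-torsor, $\cP$ is the pushout $\phi_*\cP'$.
\end{enumerate}

Now let $P\neq G$, let $\cE$ be semistable and let $\cF$ be negative. Both come from isocrystals, so $R=R(\cE,\cF)$ is defined over $k$. Assume that $R\neq\emptyset$. Then $\nu_\cE-\nu_\cF$ is a rational cocharacter of $G_{sc}$. For sufficiently divisible $h>0$ put
\begin{equation}\label{t}
t=\big(h(\nu_\cE-\nu_\cF)\big)(\pi).
\end{equation}
This element is central in $M$ and contracts $U(F)$. It acts on $\cF$, hence on $R$.

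\begin{lem}\label{frob}
The sheaf $R$ is a taut diamond. Every class in $H^*_c[R]$ is fixed by a power of $t$.
\end{lem}
\begin{proof}
As $G/U$ is quasi-affine, there are irreducible $F$-representations $V_i$ of $G$ such that $G/U\ra\bigoplus\Hom(V_i^U,V_i)$ is an immersion. The bundle $\cV_i=\mathcal Hom(\cF(V_i^U),\cE(V_i))$ is semistable. Its slope $\lambda_i\geq0$ is the weight of $\nu_\cE-\nu_\cF$ on $V_i^U$, and some $\lambda_i$ is positive.

A point of $R$ is a section of $\bigoplus\cV_i$ with values in the twist of $G/U$. To lie in the closure of $G/U$ is a closed condition, and to avoid its boundary is then an open one. Both conditions can be tested at rank one points. So $R$ is given by a locally closed subset of $[Z]$, where
\[Z=\underline{F}^m\times\Big(\BC\big(\textstyle\bigoplus_{\lambda_i>0}\cV_i\big)\setminus\{0\}\Big).\]
The second factor is a spatial diamond by \cite{FS} Proposition II.3.7. Hence $R$ is taut.

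Writing $\cV_i$ as a sum of copies of $\cO(\lambda_i)$ descends $Z$ to $\F_q$. On this model, multiplication by $(\pi^{h\lambda_i})_i$ is the absolute $q^h$-Frobenius, and it is also the action of $t^{\pm1}$. Absolute Frobenius is trivial on topological spaces. So $t$ acts on $[Z]$ as an element of $\mathrm{Gal}(k|\F_q)$. The action of $t^\Z$ therefore extends to a continuous action of $\wh\Z$. This preserves the closed $t$-stable sets $\ov{[R]}$ and $\ov{[R]}\setminus[R]$. Thus $\wh\Z$ acts smoothly on $H^*_c[R]$.
\end{proof}

\section{Steinberg representations and the open Bruhat cell}\label{s4}

In this section we assume that $G_{ad}$ is $F$-simple and isotropic, and that $\mu$ is not central. We show that $G^+$ acts on $H^*_c[\M]$ through the Steinberg representation.

\subsection{A characterization of the Steinberg representation}
In this subsection $G$ is simply connected, and we identify groups with their $F$-points. Let $P=MU$ be a proper parabolic subgroup. Let $t$ be the value at $\pi$ of a central cocharacter of $M$ which contracts $U$. Put $Q=U\rtimes L$, where $L$ is $M$ or $t^\Z$. For a representation $\sigma$ of $L$, put
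\[I(\sigma)=\ind_L^Q\sigma=C_c^\infty(U)\otimes\sigma.\]
For a representation $V$ of $Q$, let $V^\natural$ be the twist of $V_U$ by the modulus character for which $I(\sigma)^\natural=\sigma$. We call $\sigma$ \emph{quasi-unipotent} if each vector is killed by $(t^n-1)^n$ for some $n\geq 1$. We call $V$ \emph{free} if $V\cong I(\sigma)$ with $\sigma$ quasi-unipotent.

\begin{lem}\label{free}
\begin{enumerate}
\item If $V$ is free and $W_U=0$, then $\Ext^*_Q(V,W)=0$.
\item If $V^\natural$ is quasi-unipotent, there is a unique map $\kappa_V:I(V^\natural)\ra V$ inducing the identity on $V^\natural$. It is bijective if and only if $V$ is free.
\item Free representations are stable under kernels, cokernels, extensions and direct summands. For a representation of $P$, freeness does not depend on the choice of $L$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $V=I(\sigma)$. There is an exhaustive increasing filtration of $\sigma$ such that each vector in a graded piece is fixed by a power of $t$. Such a piece has a left resolution by direct sums of representations $\ind_{L_0t^{n\Z}}^L1$, with $L_0$ compact open. So we may take $V=\ind_{L_0t^{n\Z}}^Q1$.

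Choose a compact open $U_0\subset U$ which is normalized by $L_0$ and satisfies $tU_0t^{-1}\subset U_0$. The space $C_c^\infty(U)$ is the union of the $C_c(U/t^{nj}U_0t^{-nj})$, $j\in\Z$. The telescope of this union gives a projective resolution
\[0\ra\ind_{U_0L_0}^Q1\ra\ind_{U_0L_0}^Q1\ra V\ra0.\]
Applying $\Hom_Q(-,W)$ gives the endomorphism $1-T$ of $W^{U_0L_0}$, where
\[Tw=\sum_{u\in U_0/t^nU_0t^{-n}}ut^nw.\]
Now $T^jw$ is a multiple of $t^{nj}$ applied to the average of $w$ over $t^{-nj}U_0t^{nj}$. This vanishes for large $j$, because $W_U=0$. So $1-T$ is bijective.

(2) For quasi-unipotent $\sigma$, part (1) gives
\[\Hom_Q(I(\sigma),V)=\Hom_Q(I(\sigma),V_U)=\Hom_L(\sigma,V^\natural).\]
This proves (2). Part (3) follows, since $\kappa$ is natural and both $I$ and $(-)^\natural$ are exact.
\end{proof}

The first half of the next proof is a form of Bernstein's cohomological duality, cf. \cite{SS97}.

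\begin{prop}\label{criterion}
A representation $V$ of $G$ whose restriction to $P$ is free is a direct sum of copies of the Steinberg representation.
\end{prop}
\begin{proof}
We may extend scalars to $\C$ and assume that $V$ lies in one Bernstein block \cite{BD}. Let $\mathrm{Iw}$ be an Iwahori subgroup which has an Iwahori decomposition with respect to $MU$.

\emph{Step 1: $V$ is generated by $V^{\mathrm{Iw}}$.} Let $E$ be any vector space. Let $W$ be the kernel of the integration map $C_c^\infty(P)\otimes E\ra C_c^\infty(U\backslash P)\otimes E$, where $P$ acts by right translation. Since $U$ is normal in $P$, we have $W_U=0$. Inducing to $G$, Frobenius reciprocity and Lemma \ref{free} give
\[\Ext^i_G(V,C_c^\infty(G)\otimes E)=\Ext^i_G(V,C_c^\infty(U\backslash G)\otimes E).\]
The group $G$ acts on the left hand side through left translations, and we see that $U$ acts trivially. The conjugates of $U$ generate $G$, by the Kneser-Tits property over $F$. So $G$ acts trivially.

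Let $K$ be an open normal subgroup of $\mathrm{Iw}$. Then $\ind_K^GE$ is a direct summand of $C_c^\infty(G)\otimes E$, and $\ind_{\mathrm{Iw}}^GE$ is its subspace of $\mathrm{Iw}/K$-invariants. Hence
\[\Ext^i_G(V,\ind_K^GE)=\Ext^i_G(V,\ind_{\mathrm{Iw}}^GE).\]
Suppose that $V$ is not in the Iwahori block. Then the right hand side is zero. For small $K$, every projective object in the block of $V$ is a summand of some $\ind_K^GE$. The category of smooth representations has finite global dimension \cite{SS97}. A finite projective resolution of $V$ now gives $\Hom_G(V,V)=0$, so $V=0$.

\emph{Step 2.} Let $\tau$ be an irreducible subquotient of $V$. The Hecke operator $T_t=[\mathrm{Iw}\,t\,\mathrm{Iw}]$ is invertible on the finite dimensional space $\tau^{\mathrm{Iw}}$. It is given by the formula for $T$ above, with $U_0=U\cap\mathrm{Iw}$ and $n=1$. So it is nilpotent on the kernel of $\tau^{\mathrm{Iw}}\ra\tau^\natural$, and this map is injective. The map carries $T_t$ to $t$. As $\tau^\natural$ is quasi-unipotent, $\det T_t$ is a root of unity.

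Write $T_t=T_{s_1}\cdots T_{s_m}$ along a reduced expression in the affine Weyl group. This group is irreducible and $t$ has infinite order in it, so every simple reflection $s$ occurs. The eigenvalues of $T_s$ lie in $\{-1,q_s\}$, where $q_s>1$. Since $|\det T_t|=1$, every $T_s$ acts by $-1$.

This holds for every $\tau$. So $V$ has no vector fixed by a parahoric subgroup strictly containing $\mathrm{Iw}$. In other words, the Iwahori-Hecke algebra acts on $V^{\mathrm{Iw}}$ by the sign character. By \cite{Bor}, $V$ is a multiple of the Steinberg representation.
\end{proof}

\subsection{Degeneration of the modification}

\begin{prop}\label{isotropic}
As a representation of $G^+$, each $H^i_c[\M]$ is a multiple of $\St_G$. The same holds for its quotient $H^i_c[\M^\circ]$.
\end{prop}
\begin{proof}
Let $P=MU$ be a maximal proper $F$-parabolic subgroup, and put $\cE=\cE_b$. We check the hypothesis of Proposition \ref{criterion}.

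\emph{Step 1: the smaller Bruhat strata.} Stratify $\M$ by the position $\mu'$ of the modification relative to the constant $P$-reduction of the trivial bundle. Call the strata $\M^{\mu'}$. Let $\Fl_{\mu'}$ be the flag variety of modifications $\cF_y$ of the trivial $M$-bundle, of type $\mu'$. Let $Z_{\mu'}$ be the diamond of pairs $(y,\cP)$ with $y\in\Fl_{\mu'}$ and $\cP\in R(\cE,\cF_y)$.

The trivializations of a $U$-torsor on $X_S$ form a $U(F)$-torsor over $S$, by \cite{FS} Proposition II.2.5 and d\'evissage. By (B1), a geometric fiber of $\M^{\mu'}\ra Z_{\mu'}$ is therefore a $U(F)$-torsor over an affine space. Lemma \ref{disc} gives $H^*_c[\M^{\mu'}]=0$ for $\mu'\neq\mu$. The remaining stratum $\M^\mu$ is a $U(F)$-torsor over $Z_\mu$. This step does not use that $P$ is maximal.

\emph{Step 2: unstable Levi bundles.} The non empty geometric fibers of $Z_\mu\ra\Fl_\mu\times\Red_P(\cE)$ are copies of $\underline{\Aut}(\cF_y)$. By Lemma \ref{disc} we may discard the locus where $\cF_y$ is not semistable. Let $S\subset\Fl_\mu$ be the semistable locus, and let $f:Y\ra S$ be its preimage in $\M^\mu$. We have shown that $H^*_c[\M]=H^*_c[Y]$ as representations of $P(F)$.

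At geometric points of $S$, the bundle $\cF_y$ is isomorphic to a fixed semistable $\cF$. The degree of $\fu_\cF$ is the sum of the numbers $\lan\alpha,\mu\ran$ over the roots of $U$. It is negative, as $\mu$ is antidominant and not central. Since $P$ is maximal, all slopes of $\fu_\cF$ have the same sign. So $\cF$ is negative. Define $R=R(\cE,\cF)$ over $k$, and $t$ as in \eqref{t}. The group $Q=U(F)\rtimes t^\Z$ acts trivially on $S$.

\emph{Step 3: the fibers of $f$.} Let $y:\Spa\,K\ra S$ be a geometric point, and choose $\cF_y\cong\cF$. By (B2) we have a homomorphism $\phi:U_\cF\ra U$ on $X_K$. The fiber $Y_y$ is the $U(F)$-torsor over $\Spa\,K\times_kR$ of trivializations of $\phi_*\cP$.

The Lie algebra map of $\phi$ is a section of $\fu_\cF^\vee\otimes\fu$, which has positive slopes. Its coordinates lie in spaces $B_K^{\varphi^s=\pi^a}$ with $a,s>0$, and these equal $(B_K^+)^{\varphi^s=\pi^a}$ by \cite{FF} Proposition 4.1.3. Here $B_K^+$ is the closure of $W_{\cO_F}(\cO_K)[1/\pi]$ in $B_K$. Any continuous map $\cO_K\ra A^+$ to a perfectoid pair $(A,A^+)$ induces $B_K^+\ra B_A$. So $\phi$ extends over $\Spd\,\cO_K$. The extension is still a homomorphism commuting with $t$, since these conditions are identities in $B_K^+\subset B_K$. Over the residue field $k'$ of $K$ the extension is trivial, because $W_{\cO_F}(k')[1/\pi]^{\varphi^s=\pi^a}=0$.

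The trivializations of $\phi_*\cP$ thus form a $U(F)$-torsor
\[\ov Y\ra\Spd\,\cO_K\times_kR,\]
with an action of $Q$. It contains $Y_y$ as an open subspace. The closed complement is $U(F)\times(\Spd\,k'\times_kR)$, where $t$ acts on $U(F)$ by conjugation. By Lemma \ref{bigdisc}, $H^*_c[\ov Y]=0$. Excision and Lemma \ref{kunneth} give
\[H^i_c[Y_y]\cong I(H^{i-1}_c[R]).\]
By Lemma \ref{frob}, this representation of $Q$ is free.

\emph{Step 4.} The sheaf $\cG=R^i[f]_!\Q$ of $Q$-modules has free stalks, by \eqref{stalk} and Lemma \ref{free}(3). For compact $Z\subset[S]$, the module $\cG(Z)$ is smooth and $\cG(Z)^\natural$ is quasi-unipotent, as both properties hold near each point. The maps $\kappa$ therefore define a map of sheaves $C_c^\infty(U(F))\otimes\cG^\natural\ra\cG$. It is bijective on stalks. Compactly supported cohomology commutes with filtered colimits, so
\[H^j_c([S],\cG)=I\big(H^j_c([S],\cG^\natural)\big)\]
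is free. By the Leray spectral sequence and Lemma \ref{free}(3), $H^*_c[Y]$ is free.
\end{proof}

\section{Weight zero cohomology and Hecke operators}\label{s5}

In this section we compare with $\ell$-adic cohomology. This proves non vanishing, and it also covers anisotropic groups. We keep the assumption that $G_{ad}$ is $F$-simple and $\mu$ is not central. Let $\Lambda=\ov\Q_\ell$, with $\ell\neq p$.

\subsection{The weight zero part}
Choose a decent representative of $b$. For sufficiently divisible $s$, let $\Xi$ be the central subgroup generated by $(s\nu_b)(\pi)$. It is trivial if $G$ is adjoint. The spaces $\M_K/\Xi$ have models over a finite extension $E'|F$, compatible with the Weil descent datum, cf. \cite{RZ} 3.48--3.49. Indeed, $b$ is defined over a finite unramified extension, and the resulting descent datum differs from the Weil one by an element of $\Xi$. We enlarge $E'$ so that it splits $G$. Let $\gamma\in W_{E'}$ be a geometric Frobenius, and $q'$ the residue cardinality of $E'$.

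For a vector space with a locally finite action of $\gamma$, let $W_0$ denote the sum of the generalized eigenspaces whose eigenvalue is a root of unity. We use the following theorem, due to Berkovich \cite{Ber00} for algebraic varieties and to Vezzani \cite{Vez} for quasi-compact rigid spaces over $E'$: there is a functorial isomorphism
\begin{equation}\label{BV}
H^i([Y_C],\Lambda)\cong W_0H^i_{\text{\'et}}(Y_C,\Lambda).
\end{equation}
It is proved in \cite{Vez} for all compact motives, so it also holds for pairs of smooth quasi-compact spaces.

\begin{prop}\label{weight}
We have $H^i_c[\M_K/\Xi]\otimes\Lambda\cong W_0H^i_c(\M_K/\Xi,\Lambda)$, compatibly with the actions of $G(F)$ and $J(F)$ on the tower.
\end{prop}
\begin{proof}
The space is smooth and partially proper. Any compact subset of its Berkovich space lies in a set $Y\setminus Y'$, where $Y'\subset Y$ are compact strictly analytic domains and $Y'$ contains the topological boundary of $Y$. Such a set is open and relatively compact. In both theories, compactly supported cohomology is thus the colimit of the groups $H^i(Y,Y')$. Now apply \eqref{BV}.
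\end{proof}

\subsection{Non vanishing}
We recall what we need from \cite{FS}. Let $i_{b'}$ denote the inclusion of a stratum of $\Bun_G$. For an irreducible $\Lambda$-representation $\tau$ of $G(F)$, let $\varphi_\tau$ be its Fargues-Scholze parameter, and put $A=i_{1!}\tau$.
\begin{itemize}
\item There is a minuscule representation $V$ of $\wh G$, with extreme weight $\mu^{\pm1}$, such that
\[R\Gamma_c(\M,\Lambda)\otimes^L_{G(F)}\tau=i_b^*T_VA[-d](-d/2)\]
(section IX.3). The sign will not matter.
\item $T_VA$ is compact and universally locally acyclic (Theorem IX.2.2). Any such sheaf is supported on finitely many strata. Its $*$-restrictions have finite length and its $!$-restrictions are admissible (section VII.7).
\item The Hecke operators extend to an action of perfect complexes on the stack of $L$-parameters (Theorem X.1.1). Evaluating parameters at $\gamma$, we get an action of conjugation equivariant vector bundles on $\wh G$. The bundle $V\otimes\cO_{\wh G}$ acts as $T_V$, and its tautological automorphism acts as $\gamma$. The ring $\cO(\wh G)^{\wh G}$ acts on $A$ by evaluation at $\varphi_\tau(\gamma)$.
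\end{itemize}
By the Cayley-Hamilton theorem, the eigenvalues of $\gamma$ on $R\Gamma_c(\M,\Lambda)\otimes^L_{G(F)}\tau$ are among those of $q'^{d/2}\varphi_\tau(\gamma)$ on $V$.

\begin{prop}\label{isotypic}
There are vector spaces $m^i$ such that $H^i_c[\M^\circ]=\St_G\boxtimes\St_J\otimes m^i$.
\end{prop}
\begin{proof}
By symmetry and Proposition \ref{isotropic}, it remains to show that $G^+$ acts trivially if $G_{ad}$ is anisotropic. We may then take $G=\mathrm{Res}_{F'|F}D^\times$, with $D$ a division algebra of degree $n$ over $F'$. We may also take $\mu=(1^{a_\iota},0^{n-a_\iota})_\iota$, where $0<a_\iota<n$ for some $\iota$. The group $G(F)/\Xi$ is compact, and $H^*_c[\M^\circ]$ is a quotient of $H^*_c[\M/\Xi]$.

Suppose that $\tau^\vee$ occurs in the latter. By Proposition \ref{weight}, $\varphi_\tau(\gamma)$ has an eigenvalue of absolute value $q'^{-d/2}$ on $V$. Up to duality $V=\bigotimes_\iota\wedge^{a_\iota}$, and $d=\sum a_\iota(n-a_\iota)$. By \cite{HKW} Theorem 6.6.1, $\varphi_\tau$ is the semisimplification of the usual parameter $\sigma\otimes\mathrm{Sp}(c)$. Here $\sigma$ has finite image, as $\tau$ has central character of finite order. If $c<n$ and $0<a<n$, all eigenvalues on $\wedge^a$ and on its dual have absolute value greater than $q'^{-a(n-a)/2}$. Hence $c=n$, which means that $\tau$ is a character.
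\end{proof}

For complexes of representations of a group $H$, put $\EP_H(N,N')=\sum(-1)^i\dim\Ext^i_H(N,N')$. The next proof rests on the invertibility of line bundles in the spectral action. At supercuspidal parameters this is used, for example, in \cite{HJ}.

\begin{prop}\label{nonzero}
Let $G$ be adjoint, and let $\tau$ be a discrete series with the same Fargues-Scholze parameter as the trivial representation. Then $N=R\Gamma_c[\M]\otimes^L_{G(F)}\tau$ has finite length, and $\EP_{J(F)}(N,N)=1$.

This applies to the Steinberg representation. In particular, some $m^i$ is non zero.
\end{prop}
\begin{proof}
The parameter of the trivial representation is read off from the constant sheaf on $\Bun_G$. It sends $\gamma$ to a conjugate of $s_0=(2\rho)(\sqrt{q'})\in\wh T$. The Steinberg representation has the same cuspidal support, hence the same parameter.

Let $\mathfrak m\subset\cO(\wh G)^{\wh G}$ be the maximal ideal of $s_0$. The group $\wh G$ is simply connected and $s_0$ is regular semisimple. So $\mathfrak m$ cuts out the reduced orbit $\wh G/\wh T$. Modulo $\mathfrak m$, the equivariant maps $V'\otimes\cO_{\wh G}\ra V''\otimes\cO_{\wh G}$ are thus given by $\Hom_{\wh T}(V',V'')$. Since $\mathfrak m$ kills $A$, the functor $V'\mapsto T_{V'}A$ to the homotopy category factors through an additive functor on representations of $\wh T$. We get objects $A_\chi$, with $A_0=A$, such that
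\[T_{V'}A=\bigoplus_\chi V'_\chi\otimes A_\chi,\]
and $\gamma$ acts on the $\chi$-summand by $\chi(s_0)$.

Let $\chi$ be the lowest weight of $V$. It has multiplicity one, and it is the only weight with $\chi(s_0)=q'^{-d/2}$. By Proposition \ref{weight}, $N=i_b^*A_\chi[-d]$. The adjunction
\[\Ext^*(T_VA,T_VA)=\Ext^*(A,T_{V^\vee\otimes V}A)\]
respects the two actions of $\gamma$. Taking the eigenspace of $\chi$ for both gives
\[\Ext^*(A_\chi,A_\chi)=\Ext^*(A,A_0)=\Ext^*_{G(F)}(\tau,\tau).\]
This has Euler characteristic $1$, as $\tau$ is a discrete series \cite{SS97}. By excision,
\[1=\sum_{b'}\EP_{G_{b'}(F)}(i_{b'}^*A_\chi,\,i_{b'}^!A_\chi).\]
If $b'$ is not basic, $G_{b'}(F)$ has non compact centre, and the term is zero. Indeed, computing with a finite projective resolution shows that it does not change under an unramified twist of the first argument. For a general twist the central characters are disjoint. The only basic stratum in the support is $b$, and it is open.
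\end{proof}

\section{Concentration in the middle degree}\label{s6}

In this section we show that $m^i=0$ for $i<d$, and finish the proof of Theorem \ref{A}. We treat all inner forms and all minuscule cocharacters together.

Let $G$ be quasi-split, with connected centre and simply connected derived group, and with no factor of type $G_2,F_4,E_8$. Fix a Borel pair $T\subset B$. Standard Levi subgroups satisfy the same conditions. Every simple adjoint local Shimura datum with $\mu\neq1$ comes from a space $\Mod_\mu(\cE,\cE')$ for such a group, with $\cE,\cE'$ semistable. All spaces in this section are over $C$.

\subsection{Three relations}
Let $P=MU$ be standard and $\cF$ a negative $M$-bundle. Let $\cE$ be the semistable $G$-bundle with the same degree in $\pi_1(G)_\Gamma$. Put $R_G(\cF)=R(\cE,\cF)$. If $\mu$ is antidominant and central in $M$, let $\cF(\mu)$ be the modification of $\cF$ of type $\mu$. It is again negative, and $\Aut\,\cF(\mu)=\Aut\,\cF$.

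The following relations are topological forms of standard properties of geometric constant terms, cf. \cite{BG}.

\begin{lem}\label{relations}
\begin{enumerate}
\item Let $\mu$ be minuscule, antidominant and central in $M$. Let $\cE,\cE'$ be the semistable $G$-bundles attached to $\cF,\cF(\mu)$. Then, equivariantly for $\Aut\,\cF\times\Aut\,\cE'$,
\[R\Gamma_c[R_G(\cF(\mu))]\cong R\Gamma_c\big[(R_G(\cF)\times\Mod_\mu(\cE,\cE'))/\Aut\,\cE\big].\]
\item Let $\cL$ be a negative $T$-bundle, and $\cF$ the semistable $M$-bundle of the same degree. Then $\cF$ is negative, and
\[R\Gamma_c[R_G(\cL)]\cong R\Gamma_c\big[(R_M(\cL)\times R_G(\cF))/\Aut\,\cF\big].\]
\item Let $\mu$ be minuscule and antidominant, and let $M$ be the centralizer of its Galois average. Then $\mu$ is central in $M$. Let $\cF_1$ be the modification of type $\mu$ of the trivial $M$-bundle. It is negative, and $H^*_c[R_G(\cF_1)]$ is a twist of the Jacquet module $H^*_c[\M]_{U(F)}$.
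\end{enumerate}
\end{lem}
\begin{proof}
We start with a remark. If $\cF$ is negative and $\cE''$ is not semistable, then $R(\cE'',\cF)$ is negligible. Indeed, it maps to the moduli space of $P$-bundles with Levi quotient $\cF$. This is a successive extension of negative Banach-Colmez spaces (\cite{FS} section V.3), hence a taut diamond. The non empty geometric fibers are copies of $\underline{\Aut}(\cE'')$, so Lemma \ref{disc} applies.

(1) Let $Y$ classify a modification $\cE''\dra\cE'$ of type $\mu$ together with a point of $R(\cE'',\cF)$. By the remark, we may discard the locus where $\cE''$ is not semistable. What remains is the space on the right. On the other hand, stratify $Y$ by Bruhat position. By (B1), the stratum $\mu'=\mu$ is $R(\cE',\cF(\mu))$, and the other strata are fibered in affine spaces of positive dimension.

(2) The slope of $\cF$ is the $W_M$-average of that of $\cL$, and $W_M$ permutes the roots of $U$. So $\cF$ is negative. The fiber of $R_G(\cL)\ra\Red_P(\cE)$ over $\cP$ is the space $R(\cP/U,\cL)$ for the group $M$. By the remark, we may discard the locus where $\cP/U$ is not semistable. What remains is the space on the right.

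(3) All Galois conjugates of $\mu$ are antidominant, so $\mu$ is central in $M$. The slope of $\cF_1$ is the Galois average of $\mu$, so $\cF_1$ is negative. In Step 1 of the proof of Proposition \ref{isotropic}, we now have $Z_\mu=R_G(\cF_1)$. Apply \eqref{quot} to the torsor $\M^\mu\ra Z_\mu$.
\end{proof}

\subsection{Induction on the rank}
Let $e(Y)\in\Z_{\geq0}\cup\{\infty\}$ be the least $i$ with $H^i_c[Y]\neq0$. Let $H$ be the automorphism group of a semistable bundle, and $H'$ the group of $F$-points of its derived group. We say that an $H$-space $Y$ is \emph{Steinberg for $H$} if each $H^i_c[Y]$ is a multiple of the Steinberg representation of $H'$. For any $H$-space $Z$, let $e'(Z)$ be the least degree in which $\St\otimes^L_{H'}R\Gamma_c[Z]$ has cohomology. By \eqref{St}, $e'(Z)=e(Z)$ if $Z$ is Steinberg.

The space $R_G(\cF)$ maps to the set of isomorphisms between the $G_{ab}$-bundles induced by $\cF$ and $\cE$. The group $H=\Aut\,\cE$ acts transitively on this set, by Kneser's theorem. So $R_G(\cF)=H\times^{H'}R^\circ$ for a fiber $R^\circ$. Suppose that $R_G(\cF)$ is Steinberg for $H$. For the quotients in Lemma \ref{relations}, formula \eqref{quot} and Lemma \ref{kunneth} then give
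\begin{equation}\label{add}
e\big((R_G(\cF)\times Z)/H\big)=e(R_G(\cF))+e'(Z).
\end{equation}

A base point identifies $R^\circ$ with the space of sections of the quotient of $\cE\times^GG_{sc}$ by the unipotent radical of a parabolic subgroup scheme. So $R^\circ$ depends only on the adjoint data, and it is a product over the simple factors.

We identify $T$-bundles with elements of $X_*(T)_\Gamma$. We say that a statement holds for \emph{deep} $\cL$ if, for some constant $c$, it holds whenever $\lan\alpha,\nu_\cL\ran<-c$ for all simple roots $\alpha$. Put
\[\epsilon_G(\cL)=e(R_G(\cL))+\lan2\rho,\nu_\cL\ran.\]
Note that $d=-\lan2\rho,\mu\ran$ for antidominant $\mu$.

\begin{prop}\label{degree}
Assume that $G_{ad}$ is $F$-simple.
\begin{enumerate}
\item Let $\mu$ be minuscule and not central, and let $\cE,\cE'$ be semistable with $\Mod_\mu(\cE,\cE')\neq\emptyset$. Then $e(\Mod_\mu(\cE,\cE'))=d$.
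\item For deep $\cL$, the space $R_G(\cL)$ is Steinberg for $\Aut\,\cE$, and $\epsilon_G(\cL)$ is a finite constant $\epsilon_G$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on the $F$-rank of $G_{ad}$. By the product decomposition of $R^\circ$, we may assume (2) for all proper Levi subgroups, simple or not.

By Propositions \ref{isotypic} and \ref{nonzero}, each $\Mod_\mu(\cE,\cE')$ is Steinberg for both groups and has $e\leq d$. Apply Lemma \ref{relations}(1) with $P=B$. It shows that $R_G(\cL(\mu))$ is Steinberg for every negative $\cL$. Since $G$ has a non central minuscule cocharacter, this gives the first assertion of (2). If $R_G(\cL)$ is Steinberg, \eqref{add} also gives
\begin{equation}\label{step}
\epsilon_G(\cL(\mu))=\epsilon_G(\cL)+\big(e(\Mod_\mu(\cE,\cE'))-d\big).
\end{equation}
The last term is finite and $\leq0$. We prove the following.

\smallskip
\noindent\textbf{Claim}: for deep $\cL$, the value $\epsilon_G(\cL)$ depends only on the class of $\cL$ in the finite group $\pi_1(G_{ad})_\Gamma$, and it is finite for at least one class.
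\smallskip

The claim implies the proposition. Minuscule cocharacters generate this finite group, so $\epsilon_G$ is finite on all classes by \eqref{step}. Now start with a deep $\cL$ of the same degree as $\cE$, and apply \eqref{step} repeatedly until the class returns. We obtain a sum of non positive terms which is zero. So each term is zero. This proves (1), and then \eqref{step} shows that $\epsilon_G$ is constant.

\emph{Proof of the claim in rank one.} Here $G_{ad}$ is a Weil restriction of $\PGL_2$ or of $\mathrm{PU}_3$. The group $X_*(T_{ad})_\Gamma\cong\Z$ is generated by an antidominant minuscule $\mu_0$, with $d=1$ or $d=2$ respectively. We first prove (1) for $\mu_0$.

At least one of the groups $\Aut\,\cE$ and $\Aut\,\cE'$ is quasi-split, and for $\mathrm{PU}_3$ both are. Divide the corresponding space $\M^\circ$ by the derived group of a quasi-split one. We get an open subspace $\Omega$ of a flag variety. By \eqref{St} and \eqref{quot},
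\[H^{i}_c[\Omega]=\St\otimes m^{i+1},\]
where $\St$ is the Steinberg representation of the other group. Taking $i=-1$ gives $m^0=0$. If $d=2$, this $\St$ is infinite dimensional, while $\dim H^0_c[\Omega]\leq1$ because the flag variety is connected. So in that case $m^1=0$ as well. This proves (1) for $\mu_0$.

By Lemma \ref{relations}(3), the space $R_G(\cL)$ for $\cL=\mu_0$ is Steinberg, with $e$ finite. By \eqref{step}, $\epsilon_G$ takes the same finite value on all positive multiples of $\mu_0$. These represent all negative $T_{ad}$-bundles, which proves the claim.

\emph{Proof of the claim in rank at least two.} Let $M$ be a proper standard Levi subgroup and let $\cL$ be deep. Let $\cF$ be as in Lemma \ref{relations}(2). By induction and \eqref{add},
\begin{equation}\label{levi}
\epsilon_G(\cL)=\epsilon_M+\lan2\rho,\nu_\cF\ran+e'(R_G(\cF)),
\end{equation}
where $e'$ refers to $\Aut\,\cF$. The right hand side depends only on the class of $\cL$ in $\pi_1(M)_\Gamma$. Taking $M$ of semisimple $F$-rank one, we see that $\epsilon_G(\cL)$ does not change when we add a simple coroot to $\cL$. Two elements of $X_*(T_{ad})_\Gamma$ with the same class in $\pi_1(G_{ad})_\Gamma$ can be joined by such steps and their inverses, staying within a bounded distance of the segment between them. This proves the first half of the claim.

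For finiteness, take a non central $\mu$, with $M$ and $\cF_1$ as in Lemma \ref{relations}(3). Put $\cF_{n+1}=\cF_n(\mu)$. By that lemma, $R_G(\cF_1)$ has non zero cohomology, and it is Steinberg both for $M(F)$ and for the automorphism group of the $G$-bundle. By Lemma \ref{relations}(1) and \eqref{add}, the same holds for every $R_G(\cF_n)$. So $e'(R_G(\cF_n))$ is finite. For $n\gg n'\gg0$, the $T$-bundle $\cL=n\mu-2n'\rho_M^\vee$ is deep and has the same degree as $\cF_n$. By \eqref{levi}, $\epsilon_G(\cL)$ is finite.
\end{proof}

\begin{thm}\label{main}
For every basic local Shimura datum, $H^i_c[\M^\circ]=0$ for $i\neq d$, and $H^d_c[\M^\circ]\cong\St_G\boxtimes\St_J$.
\end{thm}
\begin{proof}
By subsection \ref{comp}, we may assume that $G$ is adjoint and $F$-simple, and that $\mu\neq1$. By Propositions \ref{isotypic} and \ref{degree}, it remains to show that $\dim m^d=1$. Take $\tau=\St$ in Proposition \ref{nonzero}. Then
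\[N=R\Gamma_c[\M^\circ]\otimes^L_{G^+}\tau=\St_J\otimes m^d\otimes\Lambda[-d]\]
as a complex of representations of $J^+$. So $N[d]$ is the tensor product of the Steinberg representation of $J(F)$ with a representation $m$ of the finite abelian group $J(F)/\mathrm{im}\,J^+$, where $\dim m=\dim m^d$. By \eqref{St}, $\EP(N,N)$ is the dimension of the algebra of equivariant endomorphisms of $m$. This equals $1$, so $m$ is a character.
\end{proof}

\section{Period domains and Shimura varieties}\label{s7}

In this section we deduce the remaining statements of the introduction.

\subsection{Local consequences}

\begin{thm}\label{period}
The group $H^i_c[\Fl(G,\mu)^b_C]$ is $\St_G$ for $i=d-r_J$, and is zero otherwise. Assume that $\mu$ is non trivial on every $F$-simple factor of $G_{ad}$. If the Berkovich period domain has a proper retraction onto $\B(G,F)$, then $d=r_G+r_J$.
\end{thm}
\begin{proof}
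The period domain is $\M^\circ/J^+$. So the first assertion follows from Theorem \ref{main}, \eqref{quot} and \eqref{St}. By \cite{SZ}, the building is a closed subset of the period domain, and this embedding lifts to $C$. A proper retraction would make $H^{r_G}_c(\B(G,F),\Q)$ a direct summand of $H^{r_G}_c[\Fl(G,\mu)^b_C]$. The first group is non zero by \cite{BS}.
\end{proof}

\begin{cor}\label{packet}
Let $G$ be adjoint and $F$-simple, not of type $G_2,F_4,E_8$. A discrete series $\tau$ of $G(F)$ with the Fargues-Scholze parameter of the trivial representation is a twist of the Steinberg representation. In particular, if $G$ is isotropic, no supercuspidal representation has this parameter.
\end{cor}
\begin{proof}
Choose a minuscule $\mu\neq1$. By Proposition \ref{nonzero} and Theorem \ref{main}, $\St_G\otimes^L_{G^+}\tau\neq0$. So an irreducible summand of $\tau|_{G^+}$ has the cuspidal support of $\St_G$. The only discrete series with this cuspidal support is $\St_G$, cf. \cite{BW} Chapter XI.
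\end{proof}

\subsection{Shimura varieties of Hodge type}
Let $(\mathsf G,\mathsf X)$ and $p$ be as in Theorem \ref{Cthm}, and fix an embedding of the reflex field in $C$. Let $\Sh^\circ_K\subset\Sh_{K,C}^{an}$ be the good reduction locus, which is quasi-compact. Put $Y=\varprojlim_K\Sh^\circ_K$, with its Hodge-Tate period map $\pi_{HT}:Y\ra\Fl(G,\mu)_C$. Put $\Sigma=\mathsf I(\Q)\backslash\mathsf I(\A_f)$. We use the following results.
\begin{enumerate}
\item[(a)] The spaces $\Sh_{K,C}$ and $\Sh^\circ_K$ have the same $\ell$-adic cohomology (\cite{LS}, see also \cite{DHKZ}).
\item[(b)] A geometric fiber of $\pi_{HT}$ over the Newton stratum of $b'$ is the generic fiber of the canonical lift of the perfect Igusa variety $\mathrm{Ig}^{b'}$. The latter is a limit of perfections of smooth varieties, along finite maps (\cite{CS,DHKZ}).
\item[(c)] The preimage of the basic stratum is $(\M\times\Sigma)/J(\Q_p)$ (\cite{HP} section 3.3 and \cite{DHKZ}).
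\item[(d)] If $b'$ is not basic, then $H^0(\mathrm{Ig}^{b'},\C)\cong\bigoplus_\chi\chi^{\infty,p}$ as a representation of $\mathsf G(\A_f^p)$. Here $\chi$ runs over the one dimensional automorphic representations which are trivial on $\mathsf G(\R)_+$ (\cite{KS} Theorem A).
\end{enumerate}

\begin{thm}\label{global}
We have $H^i([\Sh_{K,C}],\Q)=0$ for all $K$ and all $i\neq0,d$. There is a $G^+\times\mathsf G(\A_f^p)$-equivariant isomorphism
\[\varinjlim_KH^d([\Sh_{K,C}],\C)\cong\St_G\otimes\Hom_{J^+}(\St_J,\cA_0).\]
\end{thm}
\begin{proof}
By (a) and \eqref{BV}, it suffices to compute the cohomology of the compact space $[Y]$. A finite level is recovered by taking invariants.

The space $H^0=H^0([Y],\C)$ is the sum of the characters $\chi$ in (d). Their restrictions to $\mathsf G(\A_f^p)$ are distinct, by weak approximation at $p$ and $\infty$ for the torus $\mathsf G_{ab}$, which is unramified at $p$. The corresponding functions vanish nowhere. So $H^0$ injects into the functions on each geometric fiber of $\pi_{HT}$. Over a non basic point this map is bijective, by (b) and (d).

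Over a basic point the fiber is $\Sigma$. Write $C^\infty(\Sigma)=\cA_1\oplus\cA_0$, where $\cA_1$ is spanned by the characters. By strong approximation, $\cA_1$ is the space of $\mathsf G_{der}(\A_f^p)$-invariants, so it contains the image of $H^0$. By the Hasse principle, $\mathsf I(\Q)$ and $\mathsf G(\Q)_+$ have the same image in $\mathsf G_{ab}(\Q)$, namely the elements which come from the real points of the centre. Hence $\cA_1$ and $H^0$ contain the same characters, and the image of $H^0$ is $\cA_1$.

The generic fiber of a connected smooth formal scheme is contractible \cite{Ber99}. By (b) and \eqref{stalk}, the higher direct images of $\C$ under $[\pi_{HT}]$ vanish. Let $j$ be the inclusion of the basic stratum. Using (c), we get an exact sequence of sheaves on $[\Fl(G,\mu)_C]$
\[0\ra\underline{H^0}\ra[\pi_{HT}]_*\C\ra j_!\cL_{\cA_0}\ra0.\]
The flag variety is contractible. By \eqref{quot} and Theorem \ref{main}, the cone of $H^0\ra R\Gamma([Y],\C)$ is
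\[\St_G\otimes(\St_J\otimes^L_{J^+}\cA_0)[-d].\]

The representation $\cA_0|_{J^+}$ is a direct sum of irreducible unitary representations $\tau$. Suppose that $\St_J\otimes^L_{J^+}\tau\neq0$. Then $\tau$ has the cuspidal support of the trivial representation. By Casselman's theorem (\cite{BW} XI.4), it is trivial or Steinberg on each simple factor. If it were trivial on an isotropic factor, strong approximation would put it inside $\cA_1$. So $\tau=\St_J$. By \eqref{St}, the complex $\St_J\otimes^L_{J^+}\cA_0$ is $\Hom_{J^+}(\St_J,\cA_0)$, placed in degree zero.
\end{proof}

For example, if $\St_G$ has no vector fixed by $K_p\cap G^+$, then every component of $[\Sh_{K^pK_p,C}]$ is rationally acyclic. If $\Sh_K$ is proper and has a strictly semistable model, the theorem gives the rational cohomology of the dual complex of its geometric special fiber.

We end with two open problems. First, our results have rational coefficients. This is used in Proposition \ref{criterion}, in section \ref{s5}, and whenever we divide by a compact group. We do not know whether Theorem \ref{main} holds over $\Z$. Second, Theorem \ref{period} says that the period domain has the compactly supported cohomology of $\B(G,F)\times\R^{d-r_G-r_J}$, for non-degenerate $\mu$. It would be interesting to realize this by a proper homotopy equivalence which extends the embedding of \cite{SZ}.

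\end{document}
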